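\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\drift}{drift}
\DeclareMathOperator{\diam}{diam}
\allowdisplaybreaks

\title{On Approximability of Euclidean $k$-Median:\\ A $(3/2+\eps)$-Approximation via $\ell_2^2$ Swaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

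\begin{document}
\maketitle

\begin{abstract}
The Euclidean $k$-median problem is to choose $k$ centers for a set of points in $\R^d$ so as to minimize the sum of distances from the points to their nearest centers. In general metrics, the approximation threshold of $k$-median is $1+2/e\approx1.736$. Euclidean geometry has so far improved on this only slightly, to $1.71955$, whereas the hardness factor under the Johnson Coverage Hypothesis is about $1.27$.

In this paper, we give a randomized polynomial-time $(3/2+\eps)$-approximation for Euclidean $k$-median, with $k$ and $d$ part of the input. This closes about half of the gap. The guarantee holds both with prescribed candidate centers and with arbitrary centers. Our main tool is a swap lemma for the $\ell_2^2$ cost: the points served by a fractional center can exchange their assignments until all of them rely on one common unit of centers, and the cost of the exchange is only a covariance. We pass from squared distances to distances by applying the lemma at all scales at once.

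We then give a short argument that enforces the budget of $k$ centers at a loss of $1+\eps$. The same rounding also yields a $(3+\eps)$-approximation for Euclidean $k$-means and a $1.352$-approximation for Euclidean facility location, where the best ratios in the literature are $11/3+\eps$ and $1.4561$.
\end{abstract}

\section{Introduction}
Most clustering objectives make sense in any metric space, but the data to which they are applied usually consists of vectors. A basic problem is therefore to understand how much Euclidean geometry helps an algorithm when neither the dimension nor the number of clusters is bounded.

For lower bounds there is a general framework. Cohen-Addad, Karthik and Lee~\cite{CKL22} introduced the Johnson Coverage Hypothesis ($\mathsf{JCH}$) and derived from it hardness factors for Euclidean $k$-median and $k$-means. Karthik, Lee, Rabani, Schwiegelshohn and Zhou~\cite{KLRSZ25} extended the framework to $\ell_2^2$ min-sum clustering, and asked how the gap between hardness and algorithms for that objective can be narrowed. Their own algorithms rest on a Euclidean identity: the sum of squared distances within a cluster is determined by its size and its variance.

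The gap is wide even for the center-based objectives from which the framework originates. The case of $k$-median is particularly striking. In general metrics, its approximation threshold is now known to be $1+2/e\approx1.736$~\cite{JMS02,Ope26}. With prescribed candidate centers in Euclidean space, $\mathsf{JCH}$ rules out factors below $1+(\sqrt3-1)/e\approx1.27$~\cite{CKL22}. The best Euclidean algorithm has ratio $1.71955$~\cite{BGH26b}, which is within one percent of the threshold for general metrics.

\begin{question}\label{q:main}
Is $k$-median substantially easier to approximate in high-dimensional Euclidean space than in general metrics?
\end{question}

A second difficulty concerns the number of centers. Algorithms for $k$-median are usually designed first to open $k$ centers in expectation. Turning this into a hard constraint without losing in the ratio has required intricate arguments~\cite{CGL25,BGH26a,Ope26}.

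\begin{question}\label{q:budget}
Is there a simple lossless way to make iterative rounding respect the budget $k$?
\end{question}

\subsection{Our Contributions}
We answer both questions in the affirmative. In the \emph{discrete} version of a clustering problem, the centers must come from a given finite subset of $\R^d$. In the \emph{continuous} version they are arbitrary.

\paragraph{Euclidean $k$-median.} Our main result answers Question~\ref{q:main}.

\begin{theorem}\label{thm:median}
For every fixed $\eps>0$, there is a randomized polynomial-time algorithm that, with high probability, computes a $(3/2+\eps)$-approximation to Euclidean $k$-median using at most $k$ centers. This holds for both the discrete and the continuous version.
\end{theorem}

\paragraph{Euclidean $k$-means and facility location.} The proof of Theorem~\ref{thm:median} passes through squared distances, and gives the following along the way.

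\begin{theorem}\label{thm:means}
The statement of Theorem~\ref{thm:median} holds for Euclidean $k$-means with ratio $3+\eps$.
\end{theorem}

Our rounding can also preserve the probability of opening each individual center, so it accommodates opening costs.

\begin{theorem}\label{thm:ufl}
There is a randomized polynomial-time algorithm for Euclidean uncapacitated facility location, with arbitrary opening costs, whose expected cost is at most $1.352$ times the optimum.
\end{theorem}

\begin{center}
\begin{tabular}{lcc}
\hline
Euclidean problem & Best ratio in the literature & This paper\\
\hline
$k$-median & $1.71955$~\cite{BGH26b} & $3/2+\eps$\\
$k$-means & $11/3+\eps$~\cite{BGH26b} & $3+\eps$\\
Facility location & $1.4561$~\cite{BGH26b} & $1.352$\\
\hline
\end{tabular}
\end{center}

We do not determine the exact approximation thresholds of these problems, and we make no claim about the min-sum objective itself.

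\subsection{Technical Overview}

\paragraph{Iterative rounding.}
We build on the rounding scheme of Byrka, Guo, Hu, Li, Wan and Wang~\cite{BGH26a}. Given fractional openings $y$, each facility $j$ opens at rate $y_j$. Each facility $i$ selects a unit of fractional facilities and is removed when one of them opens. Openings and removals then balance in expectation.

In~\cite{BGH26a}, facility $i$ selects the unit nearest to itself. A client $p$ that loses $i$ to a newly opened facility $j$ is charged $\|p-i\|+\|i-j\|$. This bound is tight only when $j$ lies directly behind $i$ as seen from $p$. We let the selection depend on the clients of $i$, and we bound their total loss instead of the loss of each client.

\paragraph{Swapping assignments.}
Suppose every client of $i$ still holds a full unit of facilities, and let $i$ select the average of these units. Each client then gives up some facilities and receives others, while the total load on every facility stays the same. In the expansion $\|p-j\|^2=\|p\|^2-2\ip pj+\|j\|^2$, both square terms therefore cancel. What remains is the covariance between a client and the mean of its facilities. It is bounded by a variance, that is, by a normalized $\ell_2^2$ min-sum cost.

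During the rounding, clients lose facilities and are left with different amounts of mass, so plain averaging fails. Lemma~\ref{lem:swap} restores the exact balance of loads by a fixed-point argument. The fixed point is needed only in the analysis. The algorithm finds a selection that is at least as good by sorting.

\paragraph{From squared distances to distances.}
We write a distance $r$ as $\int_0^\infty\min(r,\rho)^2\,\frac{d\rho}{2\rho^2}$. Accordingly, we replace each client by a family of weighted clients, one for each scale $\rho$, which hold only the facilities within distance $\rho$. One application of the swap lemma then handles all clients and all scales.

We omit the scales below $\frac52\|p-i\|$, which makes the swap much cheaper. The price is that the distances to the facilities that $p$ gives up are overestimated. This is mostly repaid, because whenever such a facility opens, $p$ no longer needs $i$. What is left is an inequality in one variable.

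\paragraph{Opening at most $k$ centers.}
We show that the rounding exceeds its fractional budget by $O(U^{2/3})$ in expectation, where $U=\max\{1,\sum_jy_j(1-y_j)\}$. We also show that, for some $t$, a near-optimal solution differs from a computable solution in $O(t)$ centers and uses only $k-\lfloor\delta t\rfloor$ centers, where $\delta=\delta(\eps)>0$. If $t$ is small, we find it by enumeration. Otherwise, one linear constraint forces $U=O(t)$, and the spare centers absorb the excess.

\subsection{Related Works}
Constant factors for $k$-median and $k$-means follow from primal-dual methods~\cite{JV01} and local search~\cite{GT08}. Euclidean geometry was exploited in the primal-dual method by~\cite{ANSW20,CEMN22}, leading to $2.406$ for $k$-median. This was overtaken by the ratios $2+\eps$~\cite{CGL25,BGH26a} and $1+2/e+\eps$~\cite{Ope26} for general metrics. For Euclidean $k$-means, spectral dual fitting gives $3+\ln2+\eps$~\cite{ACC26}. The work closest to ours is~\cite{BGH26b}, which obtains the three earlier ratios in the table by iterative rounding.

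Several of our ingredients have precedents. The rounding scheme, and a potential that combines the surviving assignments of a client with a backup distance, come from~\cite{BGH26a}. So does the idea of spending extra openings on facilities that remove a large mass. Retaining a client's cheaper facilities after an opening is also central to~\cite{Ope26}. For clients that hold full units, our covariance bound is a form of the Markov type $2$ property of Hilbert space~\cite{Bal92}. Lemma~\ref{lem:structure} adapts the isolated pairs and the deletion argument of Cohen-Addad, Klein and Mathieu~\cite{CKM19}, and a related comparison of nearly identical clusters appears in~\cite{CGL25}. Our use of that lemma replaces the reduction of Li and Svensson~\cite{LS16}.

\subsection{Preliminaries}
We write $(a)_+=\max(a,0)$ and $S+j=S\cup\{j\}$, and $\|\cdot\|$ is the Euclidean norm. For a nonnegative vector $w$, we write $|w|$ for the sum of its entries. Positive parts of vectors and inequalities between vectors are taken coordinatewise.

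A discrete instance consists of $n$ clients $P\subset\R^d$, a finite set of facilities $F\subset\R^d$, and an integer $k$. Let $c(p,j)=\|p-j\|^z$, where $z=1$ for $k$-median and $z=2$ for $k$-means. For nonempty $S\subseteq F$, let $\cost(S)=\sum_{p\in P}\min_{j\in S}c(p,j)$. Let $\OPT$ be the minimum of $\cost(S)$ over $|S|\le k$. For both values of $z$ and every $\gamma>0$,
\begin{equation}\label{eq:triangle}
c(p,q)\le(1+\gamma)\,c(p,v)+(1+1/\gamma)\,c(v,q).
\end{equation}
A \emph{fractional solution} is a pair $(x,y)$ with $\sum_jx_{pj}=1$ and $0\le x_{pj}\le y_j\le1$ for all $p\in P$ and $j\in F$. Its value is $\val(x)=\sum_{p,j}x_{pj}c(p,j)$.

We describe the algorithms as if distances were known exactly. Computing them to polynomially many bits changes the guarantees by an exponentially small additive amount.

\begin{fact}[\cite{JV01,GT08}]\label{fact:constant}
There is an absolute constant $C_0$ such that discrete $k$-median and $k$-means have polynomial-time $C_0$-approximation algorithms.
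\end{fact}

The following standard fact (see~\cite{IKI94,BHI02}) reduces the continuous versions to the discrete ones. We include a proof for completeness.

\begin{fact}\label{fact:candidates}
For fixed $\eps>0$, one can compute in polynomial time a set $F$ that contains a $(1+\eps)$-approximate center for every nonempty $Q\subseteq P$.
\end{fact}
\begin{proof}
For $z=2$, the mean of $\lceil1/\eps\rceil$ independent uniform samples from $Q$ has expected cost at most $1+\eps$ times the optimum. So it suffices to list all such means.

For $z=1$, let $q$ be an optimal center of $Q$, with average distance $\bar r$. We include $P$ in $F$, so assume $\bar r>0$. Since $\diam(Q)/n\le\bar r\le\diam(Q)$, one of polynomially many guesses $h$ lies in $[\eps\bar r/2,\eps\bar r]$. Start at a point $v\in Q$ with $\|v-q\|\le\bar r$. For $p\in Q$, let $e_p$ be the unit vector from $v$ towards $p$, or zero if $p=v$. Then $\ip{e_p}{q-v}\ge\|p-v\|-\|p-q\|$. If $v$ is not a $(1+\eps)$-approximate center, some $p$ therefore has $\ip{e_p}{q-v}>\eps\bar r$. Moving to $v+he_p$ decreases $\|v-q\|^2$ by at least $\eps^2\bar r^2/2$. Thus it suffices to list the endpoints of all such walks with at most $2/\eps^2$ steps.
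\end{proof}

\section{A Swap Lemma for the \texorpdfstring{$\ell_2^2$}{L22} Cost}\label{sec:swap}
In this section, we show that a group of clients can agree on one common unit of facilities at a small total cost. Fix a finite set $A\subset\R^d$ and a vector $y\in\R_{\ge0}^A$, and let
\[
\W=\{w\in\R^A:\ 0\le w\le y,\ |w|\le1\}.
\]

\begin{definition}
A \emph{request} $a$ consists of a weight $\pi_a>0$, a point $p_a\in\R^d$, and a demand $x_a\in\W$. Its moments are
\[
m_a=|x_a|,\qquad M_a=\sum_{j\in A}x_{aj}(j-p_a),\qquad V_a=\sum_{j\in A}x_{aj}\|j-p_a\|^2.
\]
Given $w\in\W$, the \emph{shortfall} of the demand is $s_a=(x_a-w)_+$. A \emph{replacement} for it is a vector $o_a$ with $0\le o_a\le(w-x_a)_+$ and $|o_a|=|s_a|$.
\end{definition}

\begin{lemma}[Swap lemma]\label{lem:swap}
For every finite nonempty family of requests, there are $w\in\W$ and replacements $o_a$ such that, for all $q\in\R^d$ and $\mu\in(0,1)$,
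\begin{multline}\label{eq:swap}
\sum_a\pi_a\sum_{j\in A}(o_{aj}-s_{aj})\|j-p_a\|^2\\
\le\frac1{2\mu(1-\mu)}\sum_a\pi_a\Big[m_a\|q-p_a\|^2-2\mu\ip{q-p_a}{M_a}+\mu^2\big(\|M_a\|^2+(1-m_a)V_a\big)\Big].
\end{multline}
\end{lemma}
\begin{proof}
We first construct $w$. For $w\in\W$, let
\[
T_a(w)=x_a+(1-\theta_a)(w-x_a)_+,
\]
where $\theta_a\in[0,1]$ is the least number for which $|T_a(w)|\le1$. The second summand is the radial retraction of $(w-x_a)_+$ onto the $\ell_1$ ball of radius $1-m_a$. Hence $T_a$ is a continuous map from $\W$ to itself. It satisfies
\[
T_a(w)-w=s_a-\theta_a(w-x_a)_+,\qquad |T_a(w)|=\min(1,|w|+|s_a|)\ge|w|.
\]
By Brouwer's theorem, the $\pi$-weighted average of the maps $T_a$ has a fixed point $w$. For this $w$ we must have $|T_a(w)|=|w|$ for every $a$. So $o_a=\theta_a(w-x_a)_+$ is a replacement, and the loads balance:
\begin{equation}\label{eq:balance}
\sum_a\pi_a(s_a-o_a)=0.
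\end{equation}

Now translate so that $q=0$. Define
\[
h_{aj}=(1-\mu)p_a+\mu j,\qquad X_a=\sum_jx_{aj}h_{aj},\qquad H_a=\sum_jx_{aj}\|h_{aj}\|^2.
\]
Expanding $h_{aj}=p_a+\mu(j-p_a)$ shows that the square bracket in~\eqref{eq:swap} equals $\|X_a\|^2+(1-m_a)H_a$, which is nonnegative. If $|w|<1$, then $|T_a(w)|=|w|$ forces $s_a=o_a=0$, and we are done.

Assume $|w|=1$. Then $|(w-x_a)_+|=1-m_a+|s_a|$, so $|o_a|=|s_a|$ gives
\begin{equation}\label{eq:theta}
(1-\theta_a)|s_a|=\theta_a(1-m_a).
\end{equation}
Requests with $\theta_a=0$ have $s_a=o_a=0$, and we omit them from the sums below. For the other requests, put $u_a=\theta_ax_a+(1-\theta_a)s_a$. Then $s_a-o_a=u_a-\theta_aw$ and $|u_a|=\theta_a$. Let
\[
\bar w=\sum_jw_j\,j,\qquad \delta_a=\frac1{\theta_a}\sum_ju_{aj}\,j-\bar w.
\]
By~\eqref{eq:balance}, $\sum_a\pi_a\theta_a\delta_a=0$.

Expand the squares on the left side of~\eqref{eq:swap}. The terms $\|j\|^2$ cancel by~\eqref{eq:balance}, and the terms $\|p_a\|^2$ cancel because $|o_a|=|s_a|$. The left side therefore equals
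\begin{align*}
2\sum_a\pi_a\theta_a\ip{p_a}{\delta_a}
&=\frac2{\mu(1-\mu)}\sum_a\pi_a\theta_a\ip{(1-\mu)p_a+\mu\bar w}{\mu\delta_a}\\
&\le\frac1{2\mu(1-\mu)}\sum_a\pi_a\theta_a\|(1-\mu)p_a+\mu\bar w+\mu\delta_a\|^2\\
&=\frac1{2\mu(1-\mu)}\sum_a\frac{\pi_a}{\theta_a}\Big\|\sum_ju_{aj}h_{aj}\Big\|^2,
\end{align*}
where we used $4\ip uv\le\|u+v\|^2$. Finally, by $s_a\le x_a$, equation~\eqref{eq:theta}, and two applications of Cauchy--Schwarz,
\begin{align*}
\Big\|\sum_ju_{aj}h_{aj}\Big\|
&\le\theta_a\|X_a\|+(1-\theta_a)\sqrt{|s_a|H_a}\\
&=\theta_a\|X_a\|+\sqrt{\theta_a(1-\theta_a)}\sqrt{(1-m_a)H_a}
\le\sqrt{\theta_a}\sqrt{\|X_a\|^2+(1-m_a)H_a}.
\end{align*}
This proves~\eqref{eq:swap}.
\end{proof}

\section{A Potential Function for Euclidean Clustering}\label{sec:potential}
In this section, we analyze one step of the rounding. Fix a fractional solution $(x,y)$, and let
\[
\alpha=3/2\ \text{ if } z=1,\qquad \alpha=3\ \text{ if } z=2.
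\]
A \emph{state} consists of a nonempty set $S\subseteq F$ of open facilities and a set $A\subseteq\{j:y_j>0\}$ of live facilities. The two sets may intersect. Let $b_p(S)=\min_{j\in S}c(p,j)$, and define
\[
g_i(S)=\sum_{p\in P}x_{pi}\big(b_p(S)-\alpha\,c(p,i)\big)_+,\qquad
\Phi(S,A)=\cost(S)-\sum_{i\in A}g_i(S).
\]
Since $\sum_ix_{pi}=1$, the contribution of client $p$ to $\Phi$ is
\begin{equation}\label{eq:phi}
\sum_{i\in A}x_{pi}\min\big(\alpha\,c(p,i),\,b_p(S)\big)+\sum_{i\notin A}x_{pi}\,b_p(S).
\end{equation}
Thus $\Phi$ does not increase when $S$ grows. It is at most $\alpha\val(x)$ when $A$ is the support of $y$, and it equals $\cost(S)$ when $A$ is empty.

Let $\W$ be defined from $A$ and $y$ as in Section~\ref{sec:swap}, and suppose each $i\in A$ selects a vector $w_i\in\W$. We think of $j$ as opening at rate $y_j$ and, when it does, removing $i$ from $A$ with probability $w_{ij}/y_j$. In addition, $i$ is removed on its own at rate $1-|w_i|$. The expected rate of change of $\Phi$ is then
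\begin{equation}\label{eq:drift}
\drift=\sum_{j\in A}y_j\big(\Phi(S+j,A)-\Phi(S,A)\big)+\sum_{i\in A}\Big[\sum_{j\in A}w_{ij}\,g_i(S+j)+(1-|w_i|)\,g_i(S)\Big].
\end{equation}
The rest of this section proves the following lemma.

\begin{lemma}\label{lem:drift}
In every state, there are vectors $w_i\in\W$, for $i\in A$, with $\drift\le0$.
\end{lemma}

\subsection{Reduction to Swap Costs}
Fix a state and write $b_p=b_p(S)$. The \emph{demand} of client $p$ is the vector $\hat x_p\in\W$ with $\hat x_{pj}=x_{pj}$ if $\alpha\,c(p,j)<b_p$, and $\hat x_{pj}=0$ otherwise. Let $s_{ip}=(\hat x_p-w_i)_+$ be its shortfall with respect to $w_i$.

\begin{lemma}\label{lem:reduction}
Suppose that, whenever $\hat x_{pi}>0$, the vector $o_{ip}$ is a replacement for $\hat x_p$ with respect to $w_i$. Let
\[
L_{ip}=\sum_j(o_{ipj}-s_{ipj})\,c(p,j)-\sum_js_{ipj}\big(\alpha\,c(p,i)-c(p,j)\big)_+.
\]
Then $\drift\le\sum_{p,i}\hat x_{pi}\big(L_{ip}-(\alpha-1)\,c(p,i)\big)$.
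\end{lemma}
\begin{proof}
We bound the contribution of one client $p$, and drop $p$ from the notation. Write $c_j=c(p,j)$ and $\beta_j=\min(b,c_j)$, and let $m=|\hat x|$ and $R=\sum_j\hat x_jc_j$. Note that $\beta_j=c_j$ whenever $\hat x_j>0$. By~\eqref{eq:phi}, adding $j$ to $S$ changes the contribution of $p$ to $\Phi$ by
\[
-(1-m)(b-\beta_j)-\sum_i\hat x_i(\alpha c_i-\beta_j)_+.
\]
The contribution of $p$ to $g_i(S)$ is $\hat x_i(b-\alpha c_i)$. Its contribution to $g_i(S+j)$ is
\[
\hat x_i(\beta_j-\alpha c_i)_+=\hat x_i\big(\beta_j-\alpha c_i+(\alpha c_i-\beta_j)_+\big).
\]
Hence its contribution to~\eqref{eq:drift} is exactly
\begin{equation}\label{eq:client}
-(1-m)\sum_jy_j(b-\beta_j)+\sum_i\hat x_i\Big[b-\alpha c_i-\sum_jw_{ij}(b-\beta_j)-\sum_j(y_j-w_{ij})(\alpha c_i-\beta_j)_+\Big].
\end{equation}
We bound the three sums over $j$ from below. Since $y\ge\hat x$, the first is at least $mb-R$. Since $w_i\ge\hat x-s_i+o_i\ge0$ and $|o_i|=|s_i|$, the second is at least
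\[
\sum_j(\hat x_j-s_{ij}+o_{ij})(b-c_j)=mb-R-\sum_j(o_{ij}-s_{ij})c_j.
\]
Since $y-w_i\ge s_i$, the third is at least $\sum_js_{ij}(\alpha c_i-c_j)_+$. So~\eqref{eq:client} is at most
\[
-(mb-R)+mb-\alpha R+\sum_i\hat x_iL_i=\sum_i\hat x_iL_i-(\alpha-1)R.\qedhere
\]
\end{proof}

If $\hat x_{pi}=0$ for all $p$, the choice of $w_i$ is irrelevant. We ignore such facilities when choosing the vectors $w_i$ below.

\subsection{Squared Distances}
\begin{proof}[Proof of Lemma~\ref{lem:drift} for $z=2$]
For each $i$, create one request for every client $p$ with $\hat x_{pi}>0$. It has weight $\hat x_{pi}$, point $p$ and demand $\hat x_p$. Its moments $m_p,M_p,V_p$ do not depend on $i$. Let $w_i$ and $o_{ip}$ be given by Lemma~\ref{lem:swap}, and apply~\eqref{eq:swap} with $q=i$ and $\mu=1/2$. Summing over $i$,
\begin{align*}
\sum_{p,i}\hat x_{pi}L_{ip}
&\le2\sum_{p,i}\hat x_{pi}\Big[m_p\|i-p\|^2-\ip{i-p}{M_p}+\tfrac14\big(\|M_p\|^2+(1-m_p)V_p\big)\Big]\\
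&=2\sum_p\Big[\Big(m_p+\frac{m_p(1-m_p)}4\Big)V_p-\Big(1-\frac{m_p}4\Big)\|M_p\|^2\Big]\le2\sum_pV_p.
\end{align*}
Since $V_p=\sum_i\hat x_{pi}\,c(p,i)$ and $\alpha-1=2$, Lemma~\ref{lem:reduction} gives $\drift\le0$.
\end{proof}

\subsection{Distances}
For $k$-median, we need the following inequality about a single client. We prove it in Section~\ref{sec:inequality}. For $r,r'>0$, define
\[
\Lambda(r,r')=\left(\frac{\big(\frac52r-r'\big)_+^2}{5r}-\Big(\frac32r-r'\Big)_+\right)_+.
\]

\begin{lemma}\label{lem:inequality}
Let $v_i$ be finitely many nonzero vectors, with lengths $r_i$ and weights $\xi_i\ge0$ of total at most $1$. For $\rho>0$, let
\[
m_\rho=\sum_{j:\,r_j\le\rho}\xi_j,\qquad M_\rho=\sum_{j:\,r_j\le\rho}\xi_jv_j,\qquad V_\rho=\sum_{j:\,r_j\le\rho}\xi_jr_j^2,
\]
and let
\[
I_i=\int_{5r_i/2}^\infty\Big[\frac{25}{24}m_\rho r_i^2-\frac56\ip{v_i}{M_\rho}+\frac16\big(\|M_\rho\|^2+(1-m_\rho)V_\rho\big)\Big]\frac{d\rho}{\rho^2}.
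\]
Then $\sum_i\xi_iI_i+\sum_{i,j}\xi_i\xi_j\Lambda(r_i,r_j)\le\frac12\sum_i\xi_ir_i$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:drift} for $z=1$]
For fixed $x,y,S,A$, the minimum of~\eqref{eq:drift} over the vectors $w_i$ is a continuous function of the positions of the clients. We may therefore assume that $r_{pj}=\|p-j\|$ is positive for all $p$ and $j$. Let $\hat x_p^\rho$ be the restriction of $\hat x_p$ to $\{j:r_{pj}\le\rho\}$.

Fix $i$. For every client $p$ with $\hat x_{pi}>0$ and every $\rho\ge\frac52r_{pi}$, create a request with point $p$, demand $\hat x_p^\rho$ and weight $\hat x_{pi}\,d\rho/(2\rho^2)$. The demand is a right-continuous step function of $\rho$. Merging equal requests thus gives a finite family with finite positive weights. Lemma~\ref{lem:swap} provides $w_i$, with shortfalls $s_{ip}^\rho$ and replacements $o_{ip}^\rho$. With $q=i$ and $\mu=2/5$, inequality~\eqref{eq:swap} reads
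\begin{equation}\label{eq:scales}
\sum_p\hat x_{pi}\int_{5r_{pi}/2}^\infty\sum_j(o_{ipj}^\rho-s_{ipj}^\rho)\,r_{pj}^2\,\frac{d\rho}{2\rho^2}\le\sum_p\hat x_{pi}I_{pi}.
\end{equation}
Here $I_{pi}$ is the quantity $I_i$ of Lemma~\ref{lem:inequality} for the vectors $v_j=j-p$ and weights $\xi_j=\hat x_{pj}$.

We next combine the replacements at the different scales into one. Fix $p$ as well, drop the subscripts $i$ and $p$, and put $\rho_0=\frac52r_{pi}$. Let $o$ be obtained by taking mass $|s|$ from $(w-\hat x)_+$ in order of increasing distance from $p$. Enough mass is available, because $\hat x^\rho=\hat x$ for large $\rho$. Thus $o$ is a replacement for $\hat x$.

For $\rho\ge\rho_0$, the restriction of $o^\rho$ to $\{j:r_j\le\rho\}$ is bounded by $(w-\hat x)_+$ and has mass at most $|s|$. By the greedy choice of $o$,
\[
\sum_jo_j(\rho^2-r_j^2)_+\ge\sum_jo_j^\rho(\rho^2-r_j^2)_+\ge\sum_jo_j^\rho(\rho^2-r_j^2).
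\]
Also $\sum_js_j(\rho^2-r_j^2)_+=\sum_js_j^\rho(\rho^2-r_j^2)$. Subtracting, and using $|o|=|s|$ and $|o^\rho|=|s^\rho|$, we obtain
\begin{equation}\label{eq:onescale}
\sum_j(o_j-s_j)\min(r_j,\rho)^2\le\sum_j(o_j^\rho-s_j^\rho)\,r_j^2.
\end{equation}
For every $r\ge0$, direct integration gives
\[
\frac{\rho_0}2+\int_{\rho_0}^\infty\min(r,\rho)^2\,\frac{d\rho}{2\rho^2}=r+\frac{(\rho_0-r)_+^2}{2\rho_0}.
\]
Integrating~\eqref{eq:onescale} therefore yields
\[
\sum_j(o_j-s_j)\,r_j\le\int_{\rho_0}^\infty\sum_j(o_j^\rho-s_j^\rho)\,r_j^2\,\frac{d\rho}{2\rho^2}+\sum_js_j\frac{(\rho_0-r_j)_+^2}{2\rho_0}.
\]
Since $0\le s\le\hat x$ and $\alpha=3/2$, it follows that $L_{ip}$ is at most the last integral plus $\sum_j\hat x_{pj}\Lambda(r_{pi},r_{pj})$.

We now sum over $p$ and $i$. By~\eqref{eq:scales}, and then by Lemma~\ref{lem:inequality} for each client,
\[
\sum_{p,i}\hat x_{pi}L_{ip}\le\sum_p\Big[\sum_i\hat x_{pi}I_{pi}+\sum_{i,j}\hat x_{pi}\hat x_{pj}\Lambda(r_{pi},r_{pj})\Big]\le\frac12\sum_{p,i}\hat x_{pi}r_{pi}.
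\]
Lemma~\ref{lem:reduction} gives $\drift\le0$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:inequality}}\label{sec:inequality}

\paragraph{Reduction to pairs.}
The third term in the integrand of $I_i$ is nonnegative and does not depend on $i$. As $\sum_i\xi_i\le1$, its total contribution is at most
\[
\frac16\int_0^\infty\big(\|M_\rho\|^2+(1-m_\rho)V_\rho\big)\frac{d\rho}{\rho^2}
=\frac16\sum_i\xi_ir_i+\frac16\sum_{i,j}\xi_i\xi_j\frac{\ip{v_i}{v_j}-r_i^2}{\max(r_i,r_j)}.
\]
We integrate the first two terms exactly, and use $\frac13\sum_i\xi_ir_i\ge\frac13\sum_{i,j}\xi_i\xi_jr_i$. It then suffices to prove $\sum_{i,j}\xi_i\xi_jK_{ij}\le0$, where
\[
K_{ij}=\frac{\frac{25}{24}r_i^2-\frac56\ip{v_i}{v_j}}{\max(\frac52r_i,r_j)}+\frac{\ip{v_i}{v_j}-r_i^2}{6\max(r_i,r_j)}+\Lambda(r_i,r_j)-\frac{r_i}3.
\]
Let $\varphi_r$ be the function that equals $1$ on $(r,\frac32r]$, equals $-1$ on $(\frac23r,r]$, and vanishes elsewhere. The matrix
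\[
N_{ij}=\frac1{2\sqrt6}\cdot\frac{\ip{v_i}{v_j}}{\sqrt{r_ir_j}}+\frac1{20}\int_0^\infty\varphi_{r_i}(\rho)\,\varphi_{r_j}(\rho)\,d\rho
\]
is a sum of two Gram matrices, so $\sum_{i,j}\xi_i\xi_jN_{ij}\ge0$. Hence it is enough to show
\begin{equation}\label{eq:pair}
K_{ij}+K_{ji}+2N_{ij}\le0\qquad\text{for all } i,j.
\end{equation}

\paragraph{Reduction to one variable.}
By symmetry and homogeneity, assume $r_i=t\le1=r_j$. Write $\ip{v_i}{v_j}=t\cos\omega$ and $\sigma=\min(t,\frac25)$. We have $\Lambda(1,t)=(\frac{t^2}5-\frac14)_+=0$. The values of $\Lambda(t,1)$ and of $J(t)=\int\varphi_t\varphi_1$ are
\[
\Lambda(t,1)=\begin{cases}0&t\le\frac25,\\[2pt] \frac{5t}4-1+\frac1{5t}&\frac25\le t\le\frac23,\\[2pt] \big(\frac1{5t}-\frac t4\big)_+&\frac23\le t\le1,\end{cases}
\qquad
J(t)=\begin{cases}0&t\le\frac49,\\[2pt] \frac23-\frac{3t}2&\frac49\le t\le\frac23,\\[2pt] \frac{7t}2-\frac83&\frac23\le t\le1.\end{cases}
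\]
The coefficient of $\cos\omega$ in~\eqref{eq:pair} is $-\frac56\sigma-\frac t3+\frac t3+\sqrt{t/6}$. So the left side of~\eqref{eq:pair} is at most
\[
G(t)=\frac{25}{24}t\sigma-\frac{t^2}6-\frac t3-\frac1{12}+\Lambda(t,1)+\frac{J(t)}{10}+\Big|\sqrt{t/6}-\frac56\sigma\Big|.
\]
We show that $G\le0$ on $(0,1]$.

\paragraph{Case 1: $t\le\frac25$.}
Here $G$ is the larger of
\[
\tfrac78t^2+\tfrac12t-\tfrac1{12}-\sqrt{t/6}\qquad\text{and}\qquad\tfrac78t^2-\tfrac76t-\tfrac1{12}+\sqrt{t/6}.
\]
The first function is convex. Its values at $0$ and $\frac25$ are $-\frac1{12}$ and $\frac{77}{300}-\frac1{\sqrt{15}}$. The latter is negative because $15\cdot77^2=88935<300^2$. Since $\sqrt{t/6}\le\frac1{12}+\frac t2$, the second function is at most $\frac78t^2-\frac23t\le0$.

\paragraph{Case 2: $\frac25\le t\le\frac23$.}
Here
\[
G(t)=-\frac{t^2}6+\frac{4t}3-\frac34+\frac1{5t}-\sqrt{t/6}+\frac{J(t)}{10}.
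\]
On each of $[\frac25,\frac49]$ and $[\frac49,\frac23]$, we have $G''(t)\ge\frac2{5t^3}-\frac13>0$. It therefore suffices to check the endpoints:
\[
G(\tfrac25)=\tfrac{77}{300}-\tfrac1{\sqrt{15}}<0,\qquad G(\tfrac49)<0.26-\sqrt{2/27}<0,\qquad G(\tfrac23)=-\tfrac1{540}.
\]

\paragraph{Case 3: $\frac23\le t\le1$.}
Now $\frac13\le\sqrt{t/6}\le\frac16+\frac t4$, and so
\[
G(t)\le-\frac{(1-t)(31-10t)}{60}+\Big(\frac1{5t}-\frac t4\Big)_+.
\]
The first term is nonpositive. Its sum with $\frac1{5t}-\frac t4$ has second derivative $\frac2{5t^3}-\frac13>0$, and takes the values $-\frac1{540}$ at $\frac23$ and $-\frac1{20}$ at $1$. So this sum is nonpositive as well.

This proves~\eqref{eq:pair} and completes the proof of Lemma~\ref{lem:inequality}.\qed

\section{Opening at Most \texorpdfstring{$k$}{k} Centers}\label{sec:budget}
In this section, we turn Lemma~\ref{lem:drift} into an algorithm and answer Question~\ref{q:budget}. Apart from that lemma, the only geometry we use for discrete instances is~\eqref{eq:triangle}.

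\subsection{The Rounding Process}
Algorithm~\ref{alg:round} has a parameter $B\in[1,\infty]$. If opening a facility would remove more than $B$ units of other facilities in expectation, then it opens more often and removes proportionally less each time.

\begin{algorithm}[htb]
\caption{Rounding a fractional solution $(x,y)$, with parameter $B$ and initial facility $j_0$}
\label{alg:round}
\begin{algorithmic}[1]
\State $S\gets\{j_0\}$ and $A\gets\{j:y_j>0\}$
\While{$A\ne\emptyset$}
\For{$i\in A$}
\State Order the facilities $j\in A$ by nondecreasing $g_i(S+j)$, with $i$ first
\State Let $w_i$ be the first unit of $y$-mass in this order, or all of the mass if there is less
\EndFor
\State For $j\in A$, let $h_j=\sum_{i\in A\setminus\{j\}}y_iw_{ij}/y_j$ and $\lambda_j=\max(1,h_j/B)$
\State Perform one of the following events, chosen with probability proportional to its rate:
\State\quad \textsc{Open}$(j)$, rate $\lambda_jy_j$: add $j$ to $S$, and remove each $i\in A$ independently
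\Statex\hspace{5em} with probability $w_{ij}/(\lambda_jy_j)$
\State\quad \textsc{Discard}$(i)$, rate $1-|w_i|$: remove $i$ from $A$
\EndWhile
\State\Return $S$
\end{algorithmic}
\end{algorithm}

Placing $i$ first is consistent with the order, because $g_i(S+i)=0$. In particular, $w_{ii}=y_i$.

\begin{theorem}\label{thm:round}
Algorithm~\ref{alg:round} performs at most $3|F|$ events in expectation, and $\E[\cost(S)]\le\alpha\val(x)$. Moreover:
\begin{enumerate}
\item If $B=\infty$, then $\Pr[j\in S]\le y_j$ for every $j\ne j_0$.
\item If $U\ge\max\{1,\sum_jy_j(1-y_j)\}$ and $B=U^{1/3}$, then $\E[(|S|-|y|)_+]\le5U^{2/3}$.
\end{enumerate}
\end{theorem}
\begin{proof}
We run the algorithm as a continuous-time Markov chain with the stated rates, which does not change the output. Each live facility $i$ is removed at rate $\sum_jw_{ij}+1-|w_i|=1$, so its expected lifetime is $1$. This already gives the first item. Let $U_A=\sum_{i\in A}y_i(1-y_i)$. Since $w_{ii}=y_i$,
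\begin{equation}\label{eq:collateral}
\sum_{j\in A}y_jh_j=\sum_{i\in A}y_i\sum_{j\ne i}w_{ij}\le U_A.
\end{equation}
So the total rate is at most $3|A|$, and the expected number of events is at most $3|F|$.

As $g_i(S+j)\le g_i(S)$, the greedy vector $w_i$ minimizes the $i$-th square bracket in~\eqref{eq:drift} over $\W$. Hence $\drift\le0$ by Lemma~\ref{lem:drift}. The factors $\lambda_j\ge1$ leave the second sum in~\eqref{eq:drift} unchanged, and they multiply the nonpositive terms of the first sum. So $\Phi$ is a bounded supermartingale, and $\E[\cost(S)]\le\alpha\val(x)$.

For the second item, note that $\E\int_0^\infty U_A\,dt\le U$. Give each event \textsc{Open}$(j)$ the weight $1/\lambda_j$, and call it \emph{heavy} if $\lambda_j>1$. Let $Z$ be $\sum_{i\in A}y_i$ plus the total weight of the openings so far. At the end, $|S|\le1+Z+H$, where $H$ is the number of heavy events. A heavy event has rate $y_jh_j/B$, so $\E[H]\le U/B$ by~\eqref{eq:collateral}.

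Openings add weight at rate $\sum_{j\in A}y_j$, and live mass is removed at the same rate. So $Z$ is a martingale that starts at $|y|$. We bound the rate at which its squared jumps accumulate. In an event \textsc{Open}$(j)$, let $X$ be the removed mass other than that of $j$. Then $\E[X]=h_j/\lambda_j\le B$, and $\E[X^2]\le\E[X]^2+\E[X]$ by independence.
\begin{itemize}
\item If $\lambda_j=1$, the jump is $1-y_j-X$. It contributes at most $y_j(1-y_j)+2By_jh_j$.
\item If $\lambda_j>1$, the jump is at most $1+X$ in absolute value, and $\E[(1+X)^2]\le5B^2$. It contributes at most $5By_jh_j$.
\item The event \textsc{Discard}$(i)$ contributes $(1-|w_i|)y_i^2\le y_i(1-y_i)$.
\end{itemize}
By~\eqref{eq:collateral}, the total is at most $7BU_A$. So the final value of $Z$ has variance at most $7BU$, and
\[
\E[(|S|-|y|)_+]\le1+\sqrt{7BU}+U/B\le5U^{2/3}.\qedhere
\]
\end{proof}

\subsection{A Near-Optimal Solution with Spare Centers}
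The case $k=1$ is trivial, so let $k\ge2$. Using Fact~\ref{fact:constant}, compute a $C_0$-approximate clustering $P_1,\dots,P_k$, where parts may be empty. Let $\ell_i\in F$ minimize $\sum_{p\in P_i}c(p,\ell_i)$, and let $L=\{\ell_1,\dots,\ell_k\}$. We show that a near-optimal solution can save a number of centers proportional to its distance from $L$.

\begin{lemma}\label{lem:structure}
For every $\eps\in(0,1)$ there is $\delta>0$ with the following property. In every instance, there are an integer $0\le t\le k$ and a set $O\subseteq F$ such that
\[
|O|\le k-\lfloor\delta t\rfloor,\qquad |O\triangle L|\le6t,\qquad\cost(O)\le(1+\eps)\OPT.
\]
\end{lemma}
\begin{proof}
Let $Q_1,\dots,Q_k$ be an optimal clustering, with centers $q_1,\dots,q_k$. For $p\in P_i\cap Q_j$, put $e_p=c(p,\ell_i)+c(p,q_j)$. Then $c(\ell_i,q_j)\le2e_p$, and $\sum_pe_p\le C\cdot\OPT$ for $C=C_0+1$. Let $\gamma=\eps/(20C)$.

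Let $\phi(i)$ be the index of an optimal center nearest to $\ell_i$. Let $\nu(j)\ne j$ be the index of a nearest other optimal center to $q_j$, and put $R_j=c(q_j,q_{\nu(j)})$. Define
\[
D_j=Q_j\,\triangle\bigcup_{i:\,\phi(i)=j}P_i.
\]
Consider $p\in P_i\cap Q_j$. If $\phi(i)=j$, then $p$ lies in none of these sets. Otherwise it lies in exactly $D_j$ and $D_{\phi(i)}$, and
\[
\max(R_j,R_{\phi(i)})\le c(q_j,q_{\phi(i)})\le4\,c(\ell_i,q_j)\le8e_p.
\]
Call $j$ \emph{loose} if $|D_j|\ge\gamma^2|Q_j|$, and let $t$ be the number of loose indices. We obtain
\begin{equation}\label{eq:loose}
\sum_{j\text{ loose}}|Q_j|R_j\le\frac{16C}{\gamma^2}\OPT.
\end{equation}

Call $j$ \emph{matched} if it is not loose and has exactly one preimage under $\phi$. Every index with no preimage is loose. The indices with two or more preimages are no more numerous than those with none. Hence at least $k-2t$ indices are matched.

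\emph{Replacing matched centers.} Let $j$ be matched, with preimage $i$, and put $\Delta=c(\ell_i,q_j)$. Then $D_j=P_i\triangle Q_j$ and $|P_i\cap Q_j|\ge|Q_j|/2$. Therefore $|Q_j|\Delta\le4\sum_{p\in Q_j}e_p$. By~\eqref{eq:triangle}, every $p\in D_j$ satisfies $|c(p,\ell_i)-c(p,q_j)|\le\gamma e_p+2\Delta/\gamma$. Since $\ell_i$ is an optimal center for $P_i$,
\[
\sum_{p\in Q_j}\big(c(p,\ell_i)-c(p,q_j)\big)\le\sum_{p\in D_j}\big|c(p,\ell_i)-c(p,q_j)\big|\le\gamma\sum_{p\in D_j}e_p+8\gamma\sum_{p\in Q_j}e_p.
\]
So replacing $q_j$ by $\ell_i$, for any set of matched indices, costs at most $10\gamma C\cdot\OPT=\frac\eps2\OPT$ in total.

\emph{Deleting loose centers.} The graph with edges $\{j,\nu(j)\}$ has at most one cycle in each component, so it is $3$-colorable. Some color class contains at least $t/3$ loose indices. Moving $Q_j$ to $q_{\nu(j)}$ increases the cost by at most $\sum_{p\in Q_j}c(p,q_j)+2|Q_j|R_j$. For $\delta\le1/3$, let $T$ consist of the $\lfloor\delta t\rfloor$ loose indices of that class for which this bound is smallest. Then $\nu(T)\cap T=\emptyset$. By~\eqref{eq:loose}, moving all the clusters in $T$ costs at most $3\delta(1+32C/\gamma^2)\OPT$. We choose $\delta$ so that this is at most $\frac\eps2\OPT$.

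Obtain $O$ from the optimal solution by deleting the indices in $T$ and replacing the centers of all matched indices outside $\nu(T)$. The bounds on $|O|$ and $\cost(O)$ follow. At least $k-3t$ indices are replaced, and their preimages are distinct. Hence $|O\setminus L|\le3t$ and $|L\setminus O|\le3t$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:median} and~\ref{thm:means}}
By Fact~\ref{fact:candidates}, it suffices to treat the discrete versions. Let $\eps\in(0,1)$, and take $\delta$ from Lemma~\ref{lem:structure}. Choose a constant $t_0$ such that $5(6t)^{2/3}\le\frac\eps4\lfloor\delta t\rfloor$ for all $t>t_0$. The algorithm produces a list of sets, and returns the cheapest nonempty one of size at most $k$.

First, it lists all sets $O\subseteq F$ with $|O\triangle L|\le6t_0$. Second, for every $t$ with $t_0<t\le k$, it minimizes $\val(x)$ over the fractional solutions that satisfy the linear constraints
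\[
|y|\le k-\lfloor\delta t\rfloor,\qquad\sum_{j\in L}(1-y_j)+\sum_{j\notin L}y_j\le6t.
\]
If this program is feasible, it runs Algorithm~\ref{alg:round} on the solution $O(\eps^{-1}\log n)$ times, with $B=(6t)^{1/3}$ and any $j_0$, and lists the outputs.

Consider the pair $(t,O)$ from Lemma~\ref{lem:structure}. If $t\le t_0$, then $O$ is on the list. Otherwise $O$ is feasible for the corresponding program, so $\val(x)\le(1+\eps)\OPT$. The second constraint gives $\sum_jy_j(1-y_j)\le6t$. By Theorem~\ref{thm:round} and Markov's inequality, each run satisfies
\[
\Pr[|S|>k]\le\frac\eps4,\qquad\Pr\big[\cost(S)>(1+\eps)^2\alpha\,\OPT\big]\le\frac1{1+\eps}\le1-\frac\eps2.
\]
So each run gives a feasible $(1+\eps)^2\alpha$-approximation with probability at least $\eps/4$. Abandoning a run after $24|F|/\eps$ events lowers this probability by at most $\eps/8$, and makes the running time polynomial in the worst case. With high probability, one of the runs succeeds. Rescaling $\eps$ completes the proof.\qed

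\section{Euclidean Facility Location}
In this section, we prove Theorem~\ref{thm:ufl}. Here $z=1$, each facility $j$ has an opening cost $f_j\ge0$, and the goal is to minimize $\sum_{j\in S}f_j+\cost(S)$. We balance the two terms by opening additional facilities, in the spirit of the augmentation step of~\cite{CG99}.

\begin{proof}[Proof of Theorem~\ref{thm:ufl}]
For each $j_0\in F$, minimize $\sum_jf_jy_j+\val(x)$ over the fractional solutions with $y_{j_0}=1$. Keep the best choice, whose value is at most the optimum. Run Algorithm~\ref{alg:round} from $j_0$ with $B=\infty$. Every event now removes a live facility, so there are at most $|F|$ events. By Theorem~\ref{thm:round}, the expected opening cost is at most $\sum_jf_jy_j$, and the expected connection cost is at most $\frac32\val(x)$.

Independently, give each facility $j$ a Poisson clock of rate $y_j$, and open it if the clock rings before time $\tau=0.3518$. This adds at most $\tau\sum_jf_jy_j$ to the expected opening cost. For the analysis, let client $p$ accept each ring of $j$ with probability $x_{pj}/y_j$. The accepted rings form a Poisson process of rate $1$. So $p$ accepts a ring with probability $1-e^{-\tau}$, and in that case the first accepted facility has distribution $x_p$. Otherwise $p$ uses the output of Algorithm~\ref{alg:round}. The expected total cost is at most
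\[
(1+\tau)\sum_jf_jy_j+\Big(1+\frac{e^{-\tau}}2\Big)\val(x),
\]
and both coefficients are smaller than $1.352$.
\end{proof}

\end{document}
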